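\documentclass[10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theoremAlph}{Theorem}
\renewcommand{\thetheoremAlph}{\Alph{theoremAlph}}
\newtheorem{corollaryAlph}[theoremAlph]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\B}{\mathcal{B}}

\begin{document}

\title[Bounded Ricci Curvature and Limits without Manifold Points]{Bounded Ricci Curvature and Limit Spaces without Manifold Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
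Collapsed limits of manifolds with a lower Ricci curvature bound need not contain any manifold point. We show that this remains true under a two-sided bound. Every closed Riemannian $4$-manifold can be approximated by limits of closed $6$-manifolds of uniformly bounded Ricci curvature in which no non-empty open set is a topological manifold. For the proof we extend surgery on the fibres of a circle bundle to families of fibres over a closed weighted geodesic. We then use the holes made by earlier surgeries to deflect such geodesics into any given open set.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

Surgery on a fibre of a circle bundle is one of the few cut-and-paste operations that can be performed with control on the Ricci curvature. It replaces $D^n\times S^1$ by $S^{n-1}\times D^2$. Seen from the base, one drills a hole and lets the circles shrink to points over its boundary. Sha--Yang \cite{SY91} used this operation to construct metrics of positive Ricci curvature, and Anderson \cite{An92} carried it out on flat tori with almost vanishing Ricci curvature. Reiser \cite{Re24} showed that it produces positive Ricci curvature for every principal circle bundle over a closed Ricci-positive base of dimension at least $3$. His method is to bring the base metric into a standard form near a point without changing its $1$-jet there, to insert a doubly warped metric, and to make the circles short. In this article we develop this method to study Gromov--Hausdorff limits.

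Let $X$ be a limit of closed Riemannian $n$-manifolds $M_i$ with a uniform lower Ricci curvature bound. If the sequence does not collapse, then an open dense subset of $X$ is a manifold by Cheeger--Colding \cite{CC97}. If the Ricci curvature is also bounded above, this subset can be chosen to have a complement of codimension at least $4$, see \cite{An90,CN15}. In the collapsed case $X$ is still rectifiable and has a well-defined \emph{rectifiable dimension} \cite{CC00,CN12}. However, Hupp--Naber--Wang \cite{HNW25} constructed limits of rectifiable dimension $4$ in which no non-empty open set is a manifold, and Zhou \cite{Zh24} obtained such limits in all rectifiable dimensions at least $3$ by drilling a dense set of holes.

These examples collapse along small $2$-spheres, and their Ricci curvature is not bounded above. They leave open the question whether a limit of manifolds with $|\Ric|\leq C$ is a manifold on an open dense set; see \cite{Na20,HNW25} for discussions of the manifold structure problem. Positive results are known under further hypotheses, such as a lower sectional curvature bound \cite{BGP92}. There are also regularity theorems for Einstein $4$-manifolds of bounded Euler characteristic \cite{CT06} and for local fundamental groups of maximal rank \cite{NZ16}. To the best of our knowledge the general question has not been answered. Our main result answers it in the negative. Throughout, $|\Ric|$ denotes the operator norm.

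\begin{theoremAlph}\label{T:main}
Let $Y$ be a closed, connected Riemannian $4$-manifold with $|\Ric_Y|\leq\Lambda$ and let $\varepsilon>0$. Then there is a compact metric space $X$ with the following properties.
\begin{enumerate}
\item $X$ is the Gromov--Hausdorff limit of closed Riemannian $6$-manifolds $M_i$ with $|\Ric_{M_i}|\leq\Lambda+\varepsilon$.
\item $X$ has rectifiable dimension $4$ and $d_{GH}(X,Y)<\varepsilon$.
\item For every non-empty open set $U\subseteq X$ the image of $H_2(U;\Z/2)$ in $H_2(X;\Z/2)$ is infinite-dimensional.
\end{enumerate}
In particular, no non-empty open subset of $X$ is a topological manifold, with or without boundary.
\end{theoremAlph}

Starting from a flat torus and taking products, we obtain examples in all higher dimensions.

\begin{corollaryAlph}\label{C:dim}
Let $n\geq 6$, $4\leq k\leq n-2$ and $\varepsilon>0$. There are closed Riemannian $n$-manifolds with $|\Ric|\leq\varepsilon$ and diameter at most $1$ which converge to a space of rectifiable dimension $k$ in which no non-empty open set is a topological manifold.
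\end{corollaryAlph}

As in \cite{HNW25,Zh24}, the space $X$ results from infinitely many surgeries on ever smaller scales. The upper curvature bound causes two difficulties.

First, the circles have to collapse while the holes keep their size. Shortening the circles creates a cone angle, and rounding it off as in \cite[Lemma 3.4]{Re24} produces large Ricci curvature. We instead add a second circle and fill in a long closed geodesic of a small $2$-torus, as in Dehn filling, cf.\ \cite{An06}.

The second difficulty is more serious. After the first surgery the length $h$ of the circles is no longer constant. Our inserted pieces are Riemannian Schwarzschild metrics, and heuristically a small black hole can only be at rest at a critical point of $h$. There are no such points near an existing hole. We therefore drill along closed curves. The balancing condition for a curve is that it is a geodesic of $h^4g$, where $g$ is the metric of the base. Conditions of this kind are familiar from the theory of thin black strings \cite{EHNO10}. In Theorem \ref{T:surgery} we prove, by explicit formulas, that surgery along such a geodesic increases $\sup|\Ric|$ by an arbitrarily small amount.

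It remains to find a closed geodesic through a given open set, and for this no suitable closing lemma is available to us. We use that a thin hole deflects geodesics according to Keller's law of edge diffraction \cite{Ke62}. Together with Poincar\'e recurrence, this allows us to guide a closed geodesic to any place by finitely many auxiliary surgeries.

\begin{remark}
The bound $\varepsilon$ in Corollary \ref{C:dim} is arbitrarily small, but it is fixed along the sequence. We make no claim about limits of Einstein manifolds, nor about $n=4,5$.
\end{remark}

Section \ref{S:prel} introduces the spaces on which we operate and two local deformations. Section \ref{S:surgery} contains the surgery theorem. In Section \ref{S:webs} we construct closed geodesics through prescribed open sets, and in Section \ref{S:limit} we deduce Theorem \ref{T:main} and Corollary \ref{C:dim}.

\section{Preliminaries}\label{S:prel}

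We write $ds_k^2$ for the round metric on $S^k$ and $\alpha\cdot\beta=\frac12(\alpha\otimes\beta+\beta\otimes\alpha)$ for $1$-forms $\alpha,\beta$. Our Laplacian is $\Delta=\operatorname{tr}\Hess$.

\subsection{Warped bases}

\begin{definition}\label{D:base}
A \emph{warped base} $\B=(B,g,h)$ is a compact, connected Riemannian $4$-manifold $(B,g)$, possibly with boundary, with a smooth function $h$ that is positive on the interior $B^\circ$ and zero on $\partial B$, subject to the following condition. Each component $F$ of $\partial B$ has a collar $[0,1)\times F$, with collar coordinate $t$, and a \emph{period} $\beta_F>0$ such that
\[ \hat g=g+h^2d\theta^2 \]
extends to a smooth metric on $D^2\times F$ when $(t,2\pi\theta/\beta_F)$ are read as polar coordinates on the open disc $D^2$. We set
\[ \|\B\|=\sup_{B^\circ\times\R}|\Ric_{\hat g}|\qquad\text{and}\qquad \tilde g=h^4g\ \text{ on }B^\circ. \]
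\end{definition}

Distances in $B$ are always measured with $g$. \emph{Geodesics and their unit tangent vectors always refer to $\tilde g$.} The periods of different boundary components need not agree, so $\hat g$ does not in general define a metric on a closed $5$-manifold. One further dimension resolves this.

\begin{proposition}\label{P:filling}
For every warped base $\B$ there are closed Riemannian $6$-manifolds $M_i$ that converge to $(B,g)$ and satisfy $\limsup_i\sup|\Ric_{M_i}|\leq\|\B\|$.
\end{proposition}

\begin{proof}
On $B^\circ\times\R^2$ consider the metric $g+G$, where $G=h^2d\theta^2+d\tau^2$. Its Ricci curvature is bounded by $\|\B\|$. Let $\Gamma_i=\frac1i\Z^2$. For each boundary component $F$ the vector $v_i=\frac1i(\lfloor i\beta_F\rfloor,1)$ is primitive in $\Gamma_i$ and converges to $(\beta_F,0)$. Choose linear maps $A_i\to\mathrm{id}$ of $\R^2$ with $A_iv_i=(\beta_F,0)$. On the collar of $F$ replace $G$ by $\zeta A_i^*G+(1-\zeta)G$, where $\zeta$ is a fixed cut-off function equal to $1$ near $F$. Where $\zeta$ is locally $0$ or $1$ the new metric is locally isometric to $g+G$. The remaining region lies over a compact subset of $B^\circ$, and there the new metrics converge smoothly to $g+G$.

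Now divide by $\Gamma_i$ and collapse the circles in direction $v_i$ over each $F$. The lattice $A_i\Gamma_i$ has a basis $(\beta_F,0),(a,b)$ with $b\neq0$. Hence near $F$ the resulting space $M_i$ is the quotient of $(D^2\times F\times\R,\hat g+d\tau^2)$ by an isometry that rotates $D^2$ and translates $\R$ by $b$. So $M_i$ is a smooth closed Riemannian manifold with the asserted curvature bound. The torus $\R^2/\Gamma_i$ acts isometrically on $M_i$ with quotient $(B,g)$ and with orbits of diameter $O(1/i)$. Thus $M_i\to B$.
\end{proof}

\subsection{Local deformations}

The first deformation is the logarithmic cut-off underlying \cite[Lemma 4.2]{Re24}, see also \cite{Wr02,BH22}. For small $\eta>0$ fix a function $\chi_\eta\colon[0,\infty)\to[0,1]$ that equals $1$ on some interval $[0,\eta']$, vanishes on $[\eta,\infty)$ and satisfies
\[ |r\chi_\eta'(r)|+|r^2\chi_\eta''(r)|\leq\eta. \]
It is obtained by composing a fixed cut-off function with a small multiple of $\log(r/\eta)$.

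\begin{lemma}\label{L:interpolation}
Let $\Sigma\subset B^\circ$ be a closed submanifold and let $r$ be the radial coordinate of a tubular neighbourhood. Let $\hat g_0$ be a $\theta$-invariant metric near $\Sigma\times\R$ which has the same $1$-jet as $\hat g$ along $\Sigma\times\R$. Then, with $\chi=\chi_\eta(r)$,
\[ \Ric_{\chi\hat g_0+(1-\chi)\hat g}=\chi\Ric_{\hat g_0}+(1-\chi)\Ric_{\hat g}+O(\eta). \]
\end{lemma}

\begin{proof}
In local coordinates $\hat g_0-\hat g=O(r^2)$ and $\partial(\hat g_0-\hat g)=O(r)$, while $\partial\chi=O(\eta/r)$ and $\partial^2\chi=O(\eta/r^2)$. So on $\{r\leq\eta\}$ the $1$-jets of the three metrics differ by $O(\eta)$, and the second derivatives of the interpolated metric are $\chi\partial^2\hat g_0+(1-\chi)\partial^2\hat g+O(\eta)$. The claim follows since the Ricci tensor is affine in the second derivatives, with coefficients depending smoothly on the $1$-jet.
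\end{proof}

The second deformation turns almost geodesics into geodesics.

\begin{lemma}\label{L:steering}
Let $c\colon[a,b]\to B^\circ$ be an embedded geodesic, let $I\subset(a,b)$ be compact and let $W\subseteq B^\circ$ be an open neighbourhood of $c(I)$. Let $c_i\to c$ be smoothly convergent curves that are geodesics outside $I$. Then for large $i$ there are functions $u_i$, supported in a fixed compact subset of $W$ and converging smoothly to $0$, such that $c_i$ is, up to parametrization, a geodesic of the warped base $(B,e^{2u_i}g,h)$.
\end{lemma}

\begin{proof}
The geodesic curvature vector $\kappa_i$ of $c_i$ is supported in $I$ and converges smoothly to $0$. For normal vectors $v$ set $u_i(\exp_{c_i(t)}v)=\zeta(|v|)\,\tilde g(\kappa_i(t),v)$, where $\zeta$ is a fixed cut-off function with small support. Then $\nabla u_i=\kappa_i$ along $c_i$. The curvature vector of $c_i$ for $e^{2u_i}\tilde g$ is a multiple of $\kappa_i-\nabla^\perp u_i=0$.
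\end{proof}

\section{Surgery with Bounded Ricci Curvature}\label{S:surgery}

Let $\xi_-,\xi_+,e$ be unit vectors at a point of $B^\circ$. We call the triple $(\xi_-,\xi_+;e)$ \emph{admissible} if $\tilde g(\xi_-,e)=\tilde g(\xi_+,e)$ and the components of $\xi_-$ and $\xi_+$ orthogonal to $e$ are linearly independent.

\begin{theorem}\label{T:surgery}
Let $\B$ be a warped base and let $\Sigma\subset B^\circ$ be either a point near which $h\equiv1$, or an embedded closed geodesic. Then for small $\eta>0$ there are warped bases $\B_\eta=(B_\eta,g_\eta,h_\eta)$ with the following properties as $\eta\to0$.
\begin{enumerate}
\item $B_\eta$ is the complement of an open tubular neighbourhood of $\Sigma$, and $(g_\eta,h_\eta)=(g,h)$ outside a neighbourhood $T_\eta$ that shrinks to $\Sigma$.
\item $\|\B_\eta\|\leq\|\B\|+o(1)$.
\item There is a surjection $\pi_\eta\colon B_\eta\to B$, homotopic to the inclusion and equal to it outside $T_\eta$, which maps $B_\eta^\circ$ homeomorphically onto $B^\circ\setminus\Sigma$. It is $(1+o(1))$-Lipschitz and changes distances by $o(1)$, uniformly.
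\item Let $c$ be a broken geodesic with a corner at $c(0)\in\Sigma$ and unit velocities $\xi_\pm=\dot c(0^\pm)$. If $\Sigma$ is a point, assume that $\xi_\pm$ are linearly independent. Otherwise assume that $(\xi_-,\xi_+;e)$ is admissible, where $e$ is tangent to $\Sigma$. Then for small $T>0$ there are geodesics $c_\eta\colon[-T,T]\to B_\eta^\circ$ of $\B_\eta$ that converge to $c$ uniformly, and smoothly on compact subsets of $[-T,T]\setminus\{0\}$.
\end{enumerate}
\end{theorem}

For a point, this is the surgery of \cite{SY91,An92,Re24}. In that case we use normal coordinates $x\in\R^4$ with $r=|x|$, and the Ricci-flat metrics
\begin{equation}\label{EQ:point}
\hat g_m=Vd\theta^2+V^{-1}dr^2+r^2ds_3^2,\qquad V=1-\frac{m^2}{r^2},\quad r\geq m.
\end{equation}
For $m>0$ they close up smoothly at $r=m$ with period $2\pi m$, and $\hat g_0$ has the same $1$-jet as $\hat g$ at $r=0$. In the next two subsections we construct the corresponding family for a closed geodesic.

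\subsection{The metric near the geodesic}

Let $\Sigma$ be an embedded closed geodesic of length $\ell$ with normal holonomy $R\in\mathrm{O}(3)$. We use coordinates $(s,x)\in\R\times\R^3$ with the identification $(s+\ell,x)\sim(s,Rx)$, and write $x=r\omega$ with $\omega\in S^2$. All constructions below are $\mathrm{O}(3)$-equivariant, so they respect this identification.

\begin{lemma}\label{L:coordinates}
There are such coordinates near $\Sigma=\{x=0\}$, and a function $w=w_0(s)+\langle a(s),x\rangle$, for which
\[ \hat g=e^{2w}ds^2+e^{-w}(d\theta^2+|dx|^2)+O(r^2). \]
\end{lemma}

\begin{proof}
Since $\Sigma$ is a geodesic, in Fermi coordinates $(t,y)$ for a parallel normal frame we have $\tilde g=dt^2+|dy|^2+O(|y|^2)$. Write $3\log h=\phi_0(t)+\langle\phi_1(t),y\rangle+O(|y|^2)$ and consider the metric $ds^2+e^{2\phi}|dx|^2$ with $\phi=\phi_0(s)+e^{\phi_0(s)}\langle\phi_1(s),x\rangle$. Its axis is a unit speed geodesic with parallel orthonormal frame $e^{-\phi_0}\partial_{x_i}$. Identify its Fermi coordinates with $(t,y)$. Then $t=s+O(r^2)$ and $y=e^{\phi_0}x+O(r^2)$, so
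\[ \tilde g=ds^2+e^{2\phi}|dx|^2+O(r^2),\qquad \phi=3\log h+O(r^2). \]
Hence $\hat g=h^{-4}ds^2+h^2(d\theta^2+|dx|^2)+O(r^2)$, and we set $w=-\frac23\phi$.
\end{proof}

\subsection{The metric on the inserted piece}

For $m>0$ let
\[ \gamma=Vd\theta^2+V^{-1}dr^2+r^2ds_2^2,\qquad V=1-\frac mr,\quad r\geq m, \]
be the Riemannian Schwarzschild metric. It is a smooth Ricci-flat metric on $N=\R^2\times S^2$, where $\R^2$ has polar coordinates $(\sqrt{r-m},\theta/2m)$. For $b\in\R^3$ define the smooth functions
\begin{gather*}
\Psi_b=\left(r-\frac m2\right)\langle b,\omega\rangle,\qquad P=\frac{r^2+mr+m^2}{3},\\
q=\frac{r^2}6+\frac{mr}3+\frac{m^2}3\log\frac rm.
\end{gather*}
On $\theta$-invariant functions, $r^2\Delta_\gamma=\partial_r(r^2-mr)\partial_r+\Delta_{S^2}$. This gives $\Delta_\gamma\Psi_b=0$ and $\Delta_\gamma q=1$.

\begin{lemma}\label{L:Ricci}
Let $w$ be a function on $\R\times N$ and set $\mu=-\frac12e^{-w}\partial_sw$. The Ricci tensor of $e^{2w}ds^2+e^{-w}\gamma$ is
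\begin{align*}
&-\tfrac32dw^2+(\Delta w)\left(\tfrac12\gamma-e^{3w}ds^2\right)-6e^w\,ds\cdot d\mu\\
&\qquad-e^{-w}\left(e^{-w}\partial_s\mu+4\mu^2\right)\gamma-4e^{2w}\left(e^{-w}\partial_s\mu+\mu^2\right)ds^2,
\end{align*}
where $d$ and $\Delta$ are taken on $(N,\gamma)$.
\end{lemma}

\begin{proof}
The slices $\{s\}\times N$ have metric $\gamma_s=e^{-w}\gamma$, unit normal $\nu=e^{-w}\partial_s$ and second fundamental form $\mu\gamma_s$. With $H=e^{-w}\Hess_{\gamma_s}e^w$, the Gauss, Codazzi and Riccati equations give
\begin{gather*}
\Ric|_{TN}=\Ric_{\gamma_s}-H-(\nu(\mu)+4\mu^2)\gamma_s,\qquad \Ric(\nu,\cdot)|_{TN}=-3d\mu,\\
\Ric(\nu,\nu)=-\operatorname{tr}_{\gamma_s}H-4(\nu(\mu)+\mu^2).
\end{gather*}
By the formulas for a conformal change,
\begin{align*}
\Ric_{\gamma_s}&=\Hess w+\tfrac12dw^2+\tfrac12(\Delta w-|dw|^2)\gamma,\\
H&=\Hess w+2dw^2-\tfrac12|dw|^2\gamma.
\end{align*}
In particular $\operatorname{tr}_{\gamma_s}H=e^w\Delta w$, and the claim follows.
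\end{proof}

The Hessian of $w$ has cancelled. For this reason the Ricci curvature stays bounded as $m\to0$ if we take $w=w_0+\Psi_a$. To make it small we need the following correction terms.

\begin{lemma}\label{L:corrections}
Let $L$ be the linearization of the Ricci tensor at the product metric $dz^2+\gamma$ on $\R\times N$. The tensors
\begin{align*}
k_1(b)&=r^2\left(|b|^2-\langle b,\omega\rangle^2\right)dr^2+r^3(r-m)\left(d\langle b,\omega\rangle\right)^2,\\
k_2&=(2m^2-P)Vd\theta^2+PV^{-1}dr^2,\\
k_3&=q\,(2dz^2-\gamma),\\
k_4(b)&=2r^2\langle b,\omega\rangle\,dz\cdot dr
\end{align*}
are smooth on $\R\times N$ and satisfy
\[ Lk_1(b)=-2d\Psi_b^2,\quad Lk_2=\gamma,\quad Lk_3=\tfrac12\gamma-dz^2,\quad Lk_4(b)=2dz\cdot d\Psi_b. \]
As $m\to0$ they converge on $\{r>0\}$ to tensors whose coefficients in the coordinates $(z,\theta,x)$ are homogeneous quadratic polynomials in $x$.
\end{lemma}

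\begin{proof}
Smoothness is clear except for $k_2$, where it follows from
\[ k_2=(2m^2-P)(Vd\theta^2+V^{-1}dr^2)+\tfrac23r(r+2m)\,dr^2. \]

The tensor $k_1$ comes from Weyl's axisymmetric ansatz \cite{We17}. Assume $|b|=1$ and write $\langle b,\omega\rangle=\cos\vartheta$. Then $\gamma$ is a doubly warped product over the surface metric $\gamma_2=V^{-1}dr^2+r^2d\vartheta^2$, with one-dimensional fibres and warping functions $f_1=\sqrt V$ and $f_2=r\sin\vartheta$. Set $\rho=f_1f_2$. Substituting $r-\frac m2=\frac m2\cosh u$ gives $\gamma_2=r^2(du^2+d\vartheta^2)$ and $\Psi_b+i\rho=\frac m2\cosh(u+i\vartheta)$. Thus $\rho$ is $\gamma_2$-harmonic and $|d\rho|^2\gamma_2=d\rho^2+d\Psi_b^2$.

Now replace $\gamma_2$ by $e^{2v}\gamma_2$. The Ricci curvatures of the fibre directions are multiplied by $e^{-2v}$, so they remain zero. The horizontal part $\Ric_{\gamma_2}-\sum_j\Hess f_j/f_j$ changes by
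\[ -(\Delta_{\gamma_2}v)\gamma_2+\rho^{-1}\left(2dv\cdot d\rho-\langle dv,d\rho\rangle\gamma_2\right). \]
For $v=t\rho^2/2$ this equals $-2t\,d\Psi_b^2$. Since $k_1(b)=\rho^2\gamma_2$, the first identity follows.

For $k_2$ let $V_t=V(1-tP)=1-\frac{m-tm^3/3}{r}-\frac t3r^2$. The Schwarzschild--de Sitter metric $(1-tm^2)^{-2}V_td\theta^2+V_t^{-1}dr^2+r^2ds_2^2$ is Einstein with constant $t$, and its derivative at $t=0$ is $k_2$. The identity for $k_3$ follows from Lemma \ref{L:Ricci} with $w=tq$.

For a $1$-form $A$ on $N$ one has $L(2dz\cdot A)=dz\cdot\delta dA$, where $\delta$ is the codifferential. For $A=r^2\langle b,\omega\rangle dr$ we compute
\[ \delta dA=2\langle b,\omega\rangle dr+(r^2V)'\,d\langle b,\omega\rangle=2d\Psi_b. \]

Finally, the four limits as $m\to0$ are
\begin{gather*}
|b|^2\langle x,dx\rangle^2+|x|^2\langle b,dx\rangle^2-2\langle b,x\rangle\langle b,dx\rangle\cdot\langle x,dx\rangle,\qquad \tfrac13\left(\langle x,dx\rangle^2-|x|^2d\theta^2\right),\\
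\tfrac16|x|^2\left(2dz^2-d\theta^2-|dx|^2\right),\qquad 2\langle b,x\rangle\,dz\cdot\langle x,dx\rangle.\qedhere
\end{gather*}
\end{proof}

\begin{proposition}\label{P:model}
There are $r_0,C>0$ and, for small $m\geq0$, metrics $\hat g_m$ on $\{m\leq r\leq r_0\}$, invariant under translations and reflections in $\theta$, such that:
\begin{enumerate}
\item For $m>0$ the metric $\hat g_m$ closes up smoothly at $r=m$ with period $4\pi m$. The metric $\hat g_0$ is smooth and has the same $1$-jet as $\hat g$ along $r=0$.
\item $|\Ric_{\hat g_m}|\leq Cr$.
\item $\hat g_m=e^{2w_0}ds^2+e^{-w_0}\gamma+O(r)$, measured with $ds^2+\gamma$ and uniformly in $m$.
\item On $\{r\geq2m\}$ we have $|\partial^j(\hat g_m-\hat g_0)|\leq Cm\,r^{-1-j}$ for $j\leq2$, in the coordinates $(s,\theta,x)$.
\end{enumerate}
\end{proposition}

\begin{proof}
All estimates below are uniform in $m$. By scaling to $m=1$ one sees that, for bounded $b$,
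\begin{equation}\label{EQ:growth}
|\nabla^j\Psi_b|=O(r^{1-j}),\quad|\nabla^jk_i|=O(r^{2-j}),\quad|\nabla^j\mathrm{Rm}_\gamma|=O(r^{-2-j}).
\end{equation}
With $w_0$ and $a$ from Lemma \ref{L:coordinates}, set $w=w_0(s)+\Psi_{a(s)}$ and $g'=e^{2w}ds^2+e^{-w}\gamma$. As $\Delta w=0$, Lemma \ref{L:Ricci} gives
\[ \Ric_{g'}=E(s)+O(r),\qquad E(s)=-\tfrac32d\Psi_{a(s)}^2+c_1(s)\gamma+c_2(s)ds^2+2ds\cdot d\Psi_{b(s)}. \]
Here $b=\frac32(a'-w_0'a)$, and $c_1,c_2$ are smooth functions determined by $w_0$.

Fix $s_0$ and let $z=e^{3w_0(s_0)/2}s$. The metric $e^{2w_0(s_0)}ds^2+e^{-w_0(s_0)}\gamma$ is a constant multiple of $dz^2+\gamma$. Let $L_{s_0}$ be the linearization of the Ricci tensor at this metric. Lemma \ref{L:corrections} provides a linear combination $K(s_0)$ of $k_1(a(s_0))$, $k_2$, $k_3$ and $k_4(b(s_0))$ with
\[ L_{s_0}K(s_0)=-E(s_0). \]
Its coefficients are smooth in $s_0$ and independent of $m$. Let $K$ be the tensor that equals $K(s_0)$ along each slice $\{s=s_0\}$, and define $\hat g_m=g'+K$. Since $K=O(r^2)$, this is a metric for small $r_0$, and (3) holds.

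To prove (2), consider a point with coordinates $s_0$ and $r$, and rescale all metrics by $r^{-2}$. By \eqref{EQ:growth} the product metric then has bounded curvature on a ball of fixed size about the point. In $C^2$ on this ball, $g'$ differs from the product metric by $O(r)$, while $K(s_0)=O(r^2)$ and $K-K(s_0)=O(r^3)$. Therefore
\[ \Ric_{g'+K}=\Ric_{g'}+L_{s_0}K(s_0)+O(r^3) \]
in the rescaled norm. In the original norm the error is $O(r)$, which proves (2) for $m>0$.

Let $\hat g_0$ be the limit as $m\to0$. It is smooth by Lemma \ref{L:corrections}, it has the required $1$-jet by Lemma \ref{L:coordinates}, and it inherits (2). On $\{r\geq2m\}$ the quantities $\gamma$, $\Psi_b$ and $k_i$ differ from their limits by $O(m/r)$, $O(m)$ and $O(mr)$, respectively, and each derivative costs at most a factor $C/r$. This gives (4).
\end{proof}

\subsection{Gluing}

We now treat both cases of Theorem \ref{T:surgery} together. The metrics \eqref{EQ:point} satisfy the estimates of Proposition \ref{P:model}, with $w_0=0$ and without the coordinate $s$.

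\begin{proof}[Proof of Theorem \ref{T:surgery} (1)--(3)]
Let $T_\eta=\{r<\eta\}$ and $B_\eta=B\setminus\{r<m\}$, with collar coordinate proportional to $\sqrt{r-m}$ at the new boundary. The metric
\[ \chi_\eta\hat g_m+(1-\chi_\eta)\hat g \]
is invariant under translations and reflections in $\theta$. It therefore has the form $g_\eta+h_\eta^2d\theta^2$, and for $m<\eta'$ it defines a warped base. On $\{r\leq\eta'\}$ its Ricci curvature is $O(\eta)$. On $\{\eta'\leq r\leq\eta\}$ it converges in $C^2$, as $m\to0$, to the metric of Lemma \ref{L:interpolation}, whose Ricci curvature is bounded by $\|\B\|+O(\eta)$. Choosing $m=m(\eta)\leq\eta\eta'$ small enough, we obtain (1) and (2).

Let $\pi_\eta$ replace $r\in[m,\eta]$ by $\psi(r)=\eta\frac{r-m}{\eta-m}$. On the tube, $g_\eta$ agrees up to a factor $1+o(1)$ with $e^{2w_0}ds^2+e^{-w_0}(V^{-1}dr^2+r^2d\omega^2)$, where $d\omega^2$ is the round metric. The same holds for $g$ with $V$ replaced by $1$. Since $V\leq1$, $\psi(r)\leq r$ and $\psi'=1+o(1)$, the map $\pi_\eta$ is $(1+o(1))$-Lipschitz.

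For the reverse estimate fix $\delta>0$ and a finite $\delta$-net of $B$ in $B\setminus\Sigma$. Join each pair of net points by a path that misses $\Sigma$ and is minimizing up to $\delta$. For small $\eta$ these paths miss $T_\eta$. Every point of $B_\eta$ can be moved radially out of $T_\eta$, and then around it to a net point, along a path of length $O(\delta+\eta)$. Hence $d_{g_\eta}\leq d_g\circ(\pi_\eta\times\pi_\eta)+O(\delta+\eta)$, which proves (3).
\end{proof}

\subsection{Geodesics after the surgery}

After rescaling by $1/m$ about a point of $\Sigma$, the metrics $\tilde g_\eta$ converge smoothly on compact subsets of $\{r>1\}$ to a constant multiple of
\begin{equation}\label{EQ:optical}
V^2\left(dz^2+V^{-1}dr^2+r^2d\omega^2\right).
\end{equation}
Here $V=1-1/r$ if $\Sigma$ is a circle. If $\Sigma$ is a point, then $V=1-1/r^2$ and there is no coordinate $z$; in this case we take $\lambda=0$ below.

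\begin{lemma}\label{L:scattering}
Let $|\lambda|<1$ and let $\omega_\pm$ be linearly independent unit vectors. Then \eqref{EQ:optical} has a complete unit speed geodesic along which, as $t\to\pm\infty$, we have $r\to\infty$ and $\omega\to\omega_\pm$, and the velocity in the coordinates $(z,x)$ tends to $(\lambda,\pm\sqrt{1-\lambda^2}\,\omega_\pm)$.
\end{lemma}

\begin{proof}
Consider geodesics for which $\omega$ moves in a great circle with angle $\varphi$, with conserved quantities $V^2\dot z=\lambda$ and $V^2r^2\dot\varphi=J>0$. They satisfy
\[ V^3\dot r^2=Q(r),\qquad Q(r)=V^2-\lambda^2-J^2/r^2. \]
We have $Q'>0$, $Q(1)<0$ and $Q(\infty)=1-\lambda^2$. So $Q$ has a single zero $r_J>1$, and the geodesic comes from infinity, turns at $r_J$ and returns to infinity. The total angle
\[ \Theta(J)=2\int_{r_J}^\infty\frac{J\,dr}{r^2\sqrt{VQ}} \]
is finite and continuous in $J$. By rotational symmetry it suffices to show that $\Theta$ takes every value in $(0,\pi)$. Let $V_J=V(r_J)$, so that
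\[ Q=V^2-V_J^2+J^2(r_J^{-2}-r^{-2}). \]

As $J\to\infty$, the radius $r_J$ is comparable to $J$, and $0\leq V^2-V_J^2\leq Cr_J(r_J^{-2}-r^{-2})$. Hence $VQ=(1+o(1))J^2(r_J^{-2}-r^{-2})$ uniformly, and $\Theta\to\pi$.

As $J\to0$, the radius $r_J$ stays bounded and $V_J\geq J/r_J$. The integral beyond a fixed large radius is $O(J)$. The rest is at most
\[ CJ\int_{V_J}^\infty\frac{dV}{\sqrt{V(V^2-V_J^2)}}=O\bigl(JV_J^{-1/2}\bigr)=O(\sqrt J). \]
Hence $\Theta\to0$, and the intermediate value theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:surgery} (4)]
By assumption $\xi_\pm$ have the form $(\lambda,\pm\sqrt{1-\lambda^2}\,\omega_\pm)$ of Lemma \ref{L:scattering}. Let $c_\eta$ be the geodesic of $\B_\eta$ whose initial point and direction, after rescaling about $c(0)$, are those of the model geodesic at its turning point. We treat positive times; negative times are analogous.

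Fix a small $\delta>0$ and then a sufficiently large $R>1/\delta$. For small $\eta$ the curve $c_\eta$ reaches $r=Rm$ at a time $t_\eta\to0$. At this time $\omega$ is within $\delta$ of $\omega_+$ and the coordinate velocity is within $\delta$ of $\xi_+$. By Proposition \ref{P:model} (4), the Christoffel symbols of $\tilde g_\eta$ on $\{r\geq2m\}$ are bounded by $C(1+m/r^2)$. As long as the velocity stays in a fixed small neighbourhood of $\xi_+$, the function $\langle x,\omega_+\rangle$ grows at a definite rate, so $r\geq C^{-1}(Rm+t-t_\eta)$. During this time the velocity changes by at most
\[ C\int_{t_\eta}^t\left(1+\frac m{r^2}\right)dt\leq C\left(t+\frac1R\right). \]
By continuity these estimates persist up to a fixed time $T>0$. Thus $c_\eta$ leaves $T_\eta$ after time $O(\eta)$, with velocity within $O(\delta+\eta)$ of $\xi_+$, and is a geodesic of $\B$ from then until time $T$. Since $\delta$ was arbitrary, the claim follows.
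\end{proof}

\section{Closed Geodesics through a Given Open Set}\label{S:webs}

In this section every warped base has a marked point $p_0\in B^\circ$ near which $h\equiv1$. A \emph{modification} $\B'$ of $\B$ is either a surgery as in Theorem \ref{T:surgery}, or a conformal change of $g$ with compact support in $B^\circ$. In both cases we require that it leaves a neighbourhood of $p_0$ unchanged. It comes with a projection $\pi\colon B'\to B$, which is the identity in the second case. We call it a \emph{$\delta$-modification} if $\|\B'\|\leq\|\B\|+\delta$ and $\pi$ is $(1+\delta)$-Lipschitz and changes distances by at most $\delta$.

\begin{proposition}\label{P:hit}
Let $U\subseteq B$ be open and non-empty, and let $\delta_1,\delta_2,\ldots>0$. There is a finite sequence of modifications of $\B$, the $j$-th being a $\delta_j$-modification, which ends with a surgery along a closed geodesic that meets the preimage of $U$.
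\end{proposition}

We first plan all surgeries in the fixed base $\B$ and then carry them out.

\begin{definition}
A \emph{web} is a finite list $\sigma_1,\dots,\sigma_N$ of closed broken geodesics in $B^\circ$ with the following properties.
\begin{enumerate}
\item The map $\bigsqcup_iS^1\to B^\circ$ given by the $\sigma_i$ is injective outside a finite set. The corners lie at pairwise distinct points different from $p_0$.
\item Each corner of $\sigma_i$, with unit velocities $\xi_\pm$, is of one of two types. At a \emph{free} corner, $h\equiv1$ nearby and $\xi_\pm$ are linearly independent. At a \emph{supported} corner, a specified smooth strand of some $\sigma_j$ with $j<i$ passes through the corner with a velocity $e$ for which $(\xi_-,\xi_+;e)$ is admissible.
\end{enumerate}
\end{definition}

\subsection{Existence of webs}

Let $S$ be the unit tangent bundle of $(B^\circ,\tilde g)$ and let $\Phi_t$ be the geodesic flow, which may be incomplete.

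\begin{lemma}\label{L:recurrence}
Almost every orbit of $\Phi$ is complete and recurrent in both time directions.
\end{lemma}

\begin{proof}
The Liouville measure of $S$ is finite. Let $F_\delta$ be the hypersurface at distance $\delta$ from $\partial B$; its $\tilde g$-volume tends to $0$ with $\delta$. By the area formula, the set of vectors whose geodesic meets $F_\delta$ within time $T$ has measure at most $CT\operatorname{vol}(F_\delta)$. A geodesic that ceases to exist within time $T$ meets $F_\delta$ for all small $\delta$. So the incomplete orbits form a null set, and Poincar\'e's recurrence theorem applies.
\end{proof}

Fix a strongly convex open ball $D$ about $p_0$ on which $h\equiv1$, and let $K_0=S|_D$. We define sets $G_n$ and $K_{n+1}$ recursively.
\begin{itemize}
\item $G_n$ consists of all $\xi\in S$ for which there are $a<0<b$ such that $t\mapsto\Phi_t\xi$ is defined and injective on $[a,b]$, and $\Phi_a\xi,\Phi_b\xi\in K_n$.
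\item $K_{n+1}$ is the union of $K_n$ and the set of all $\xi$ for which there are $e,e'\in G_n$ such that $(e',\xi;e)$ is admissible.
\end{itemize}
The admissible triples form a manifold, on which the maps $(e',\xi;e)\mapsto\xi\in S$ and $(e',\xi;e)\mapsto(e,e')\in S\times_{B^\circ}S$ are submersions. Hence all $G_n$ and $K_n$ are open. They are also increasing in $n$ and invariant under $\xi\mapsto-\xi$. Set $G=\bigcup_nG_n$ and $K=\bigcup_nK_n$.

\begin{lemma}\label{L:dense}
The set $G$ is dense in $S$.
\end{lemma}

\begin{proof}
Let $K^*$ be the union of all orbits that meet $K$, which is an open set. Suppose that the orbit of $\xi$ meets $K_n$ and is complete and recurrent in both directions. If it is not periodic, then $\xi\in G_n$. If it has least period $T$, choose $0<b<b'<T$ with $\Phi_b\xi,\Phi_{b'}\xi\in K_n$ and set $a=b'-T$; again $\xi\in G_n$. By Lemma \ref{L:recurrence}, $G$ is dense in $K^*$. Moreover $G_n\subseteq K_{n+1}$, since $G_n$ is open and $e,e'$ can be chosen close to a given $\xi$. Thus $G$, $K$ and $K^*$ have the same closure. Let $O$ be its interior. This is a non-empty, flow-invariant open set in which $G$ is open and dense.

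We claim that
\begin{equation}\label{EQ:closed}
e,e'\in O\text{ and }(e',\xi;e)\text{ admissible}\quad\Longrightarrow\quad\xi\in O.
\end{equation}
Indeed, the triples with $e,e'\in G$ are dense in the open set of admissible triples with $e,e'\in O$, and for these $\xi\in K$. So the vectors $\xi$ occurring on the left of \eqref{EQ:closed} form an open subset of $\overline K$.

Suppose that the fibre $O_p\subseteq S^3$ of $O$ over a point $p$ is neither empty nor everything. Let $C$ be a component of $O_p$, let $e_1\in C$ and let $\xi\in\partial C$, so that $\xi\notin O_p$. Choose $e\in C$ closer to $\xi$ than to $e_1$. Since $C$ is connected and contains $e$ and $e_1$, it meets the $2$-sphere with centre $e$ through $\xi$ in a non-empty relatively open set. This set contains a vector $e'$ for which $(e',\xi;e)$ is admissible, contradicting \eqref{EQ:closed}.

Hence $O=S|_\Omega$ for a non-empty open set $\Omega\subseteq B^\circ$. Any point of $\overline\Omega\cap B^\circ$ lies on a geodesic starting in $\Omega$, so it belongs to $\Omega$ by flow-invariance. As $B^\circ$ is connected, $O=S$.
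\end{proof}

\begin{lemma}\label{L:web}
Every $\xi\in G$ is tangent to the last curve of a web.
\end{lemma}

\begin{proof}
Let $\xi\in G_n$. We construct a closed curve of \emph{level} $n$, starting with the geodesic arc through $\xi$ on an interval $[a,b]$ as in the definition of $G_n$. Let $\xi'\in K_n$ be its final velocity. If $\xi'\notin K_0$, there are $n'<n$ and $e,e'\in G_{n'}$ such that $(\xi',e';e)$ is admissible. We make a corner, record the vector $e$, and follow the geodesic in direction $e'$ until its velocity lies in $K_{n'}$, as in the definition of $G_{n'}$. After at most $n$ such steps we arrive in $D$. We do the same at the initial end, using the symmetry $\xi\mapsto-\xi$. Then we join the two endpoints by two minimizing segments in $D$ through a further point of $D$. This creates three free corners.

For each recorded vector $e\in G_{n'}$ we construct in the same way a closed curve of level $n'<n$ through $e$, which supports the corresponding corner. Since the levels decrease, the process stops after finitely many steps. We list the curves in order of increasing level.

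It remains to arrange condition (1). The end times of all arcs can be varied in open intervals, so each new corner can be placed away from $p_0$ and all earlier corners. At a supported corner, $e$ can be varied in an open subset of $S^3$, and then $e'$ in an open subset of a $2$-sphere. A geodesic passes through a given point in at most countably many directions. We may therefore choose $e$ and $e'$ on two different maximal geodesics, neither of which belongs to an arc or a recorded vector chosen before. Similarly, we choose the further point in $D$ off all these geodesics and off the geodesic in $D$ through the two endpoints. Then the three free corners have linearly independent velocities.

An arc with injective lift to $S$ has no tangential self-intersection, since a geodesic cannot return to a point with the opposite velocity. So all intersections between our finitely many compact arcs are non-tangential, and there are only finitely many of them.
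\end{proof}

\subsection{Realizing a web}

We call a web \emph{clean} if it misses $p_0$ and its only multiple points are the supported corners, each of which lies on exactly its own strand and its supporting strand.

\begin{lemma}\label{L:clean}
A web can be made clean by an arbitrarily small change of its curves and an arbitrarily $C^\infty$-small conformal modification.
\end{lemma}

\begin{proof}
Since the corners lie at distinct points, each violation can be removed by moving a smooth strand off a point $p$ at which it does not support a corner. Let $c$ be a short arc of this strand about $p$, so that $c\setminus\{p\}$ meets no other strand and does not contain $p_0$. Extend $c$ to a local foliation by geodesics. The other strands and $p_0$ project to a null set in the $3$-dimensional leaf space, so there are leaves $c_i\to c$ that miss them. Using cut-off functions, pass from $c$ to $c_i$ before $p$ and back to $c$ after $p$. Apply Lemma \ref{L:steering} with $W$ a union of two small balls that miss $p_0$ and all other strands. This removes the strand from $p$ and creates no new intersections. Repeat this finitely many times.
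\end{proof}

\begin{proof}[Proof of Proposition \ref{P:hit}]
By Lemmas \ref{L:dense} and \ref{L:web} there is a web $\sigma_1,\dots,\sigma_N$ such that $\sigma_N$ meets $U$. Before each of the following steps we make the web clean by Lemma \ref{L:clean}.

Suppose that the web has a free corner. Perform the surgery of Theorem \ref{T:surgery} at this point. Let $c\colon[-T,T]\to B^\circ$ be a short piece of the web about the corner, and let $c_\eta$ be as in part (4) of the theorem. Replace the middle of $c$ by $c_\eta$, passing between the two curves near the times $\pm T/2$. By Lemma \ref{L:steering}, the new curve becomes a geodesic after a conformal change supported in two fixed small balls about $c(\pm T/2)$. These balls miss $p_0$, $T_\eta$ and the other strands, and the conformal change tends to $0$ with $\eta$. The arc $c_\eta$ stays near $c$ and cannot overlap itself, since it does not run around a closed geodesic. We thus obtain a web in the new base with one corner less.

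Once all free corners are removed, $\sigma_1$ has no corners at all. It is therefore an embedded closed geodesic, and the other curves meet it only at the corners that it supports. Perform surgery along $\sigma_1$, and remove all these corners simultaneously in the way just described. For small $\eta$ the rest of the web misses $T_\eta$, so we obtain a web $\sigma_2,\dots,\sigma_N$ in the new base. We continue in this way, ending with the surgery along $\sigma_N$.

Each modification can be made as small as we like once the preceding ones are fixed. The only exception is the conformal change following a surgery, which is made small together with that surgery by the choice of $\eta$. In particular, we can ensure that $\sigma_N$ continues to meet the preimage of $U$.
\end{proof}

\section{The Limit Space}\label{S:limit}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $\B_0=(Y,g_Y,1)$ with any marked point, so that $\|\B_0\|\leq\Lambda$. Choose $\delta_j>0$ with $\sum_j\delta_j<\varepsilon/2$. By repeated use of Proposition \ref{P:hit} we construct warped bases $\B_j$, where $\B_{j+1}$ is a $\delta_j$-modification of $\B_j$ with projection $\pi_j\colon B_{j+1}\to B_j$. We fix a countable basis of the topology of each $B_j$ as it is constructed. By a diagonal enumeration we can treat each member of each basis infinitely often, and so achieve the following.
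\begin{itemize}
\item[$(*)$] For every $l$ and every non-empty open set $W\subseteq B_l$ there are infinitely many $j\geq l$ such that $\B_{j+1}$ arises by surgery along a closed geodesic $\Sigma_j$ that meets the preimage of $W$.
\end{itemize}

Let $X$ be the inverse limit of the spaces $B_j$, with its surjective projections $p_j\colon X\to B_j$. It is compact. The functions $d_{B_j}(p_j(\cdot),p_j(\cdot))$ converge uniformly to a continuous pseudometric $d$. All compositions of the $\pi_j$ are Lipschitz with constant $\prod_j(1+\delta_j)<\infty$, so each $p_j$ is Lipschitz with respect to $d$. Hence $d$ is a metric, and by compactness it induces the inverse limit topology. The map $p_l$ changes distances by at most $\sum_{j\geq l}\delta_j$. Thus $B_j\to X$ and $d_{GH}(X,Y)<\varepsilon$. Since $\|\B_j\|\leq\Lambda+\varepsilon/2$, Proposition \ref{P:filling} and a diagonal argument prove (1).

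The rectifiable dimension is lower semicontinuous under Gromov--Hausdorff convergence of limits of $n$-manifolds with a common lower Ricci curvature bound \cite{KL18,Ki19}. As each $B_j$ has rectifiable dimension $4$, that of $X$ is at most $4$. We may assume that $\varepsilon$ is small. Then it equals $4$, since otherwise $Y$ would be a limit of such spaces of rectifiable dimension at most $3$. This proves (2).

For (3) we use homology with coefficients in $\Z/2$. We first show that spheres can be lifted approximately: for every map $f\colon S^2\to B_l^\circ$ and every $\delta>0$ there is a map $F\colon S^2\to X$ such that $p_l\circ F$ is $\delta$-close to $f$. Set $f_l=f$. Given $f_j\colon S^2\to B_j^\circ$, general position gives a map $f_j'$ into $B_j^\circ$, within $2^{-j}\delta'$ of $f_j$, that misses the point or circle on which the next surgery is performed, if there is one. Let $f_{j+1}=\pi_j^{-1}\circ f_j'$. By the uniform Lipschitz bound, the projections of the $f_j$ to any fixed $B_i$ converge uniformly. The limits are compatible and define $F$, which has the required property if $\delta'$ is small.

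Now regard $Y=B_0\supseteq B_1\supseteq\cdots$ as subspaces, and recall that $\pi_j$ is homotopic to the inclusion. Suppose that $\B_{j+1}$ arises by surgery along a circle $\Sigma_j$, and let $S_j\subset B_{j+1}^\circ$ be the boundary of a small normal disc of $\Sigma_j$. Its class maps to zero in $H_2(B_j)$. If $[S_j]=0$ in $H_2(B_{j+1})$, then a bounding chain and the normal disc form a $3$-cycle in $B_j$ with intersection number $1$ with $\Sigma_j$. Every $3$-cycle in $B_{j+1}$ has intersection number $0$ with $\Sigma_j$. So in this case the image of $H_3(B_{j+1})$ in $H_3(Y)$ is strictly smaller than that of $H_3(B_j)$. As $H_3(Y)$ is finite, this happens for only finitely many $j$.

Let $U\subseteq X$ be open and non-empty. It contains $p_l^{-1}(W)$ for some $l$ and some non-empty open set $W\subseteq B_l$. By $(*)$ there are infinitely many $j$ for which $[S_j]\neq0$ and $S_j$ can be chosen in the preimage of $W$. Lifting these spheres approximately, we obtain classes $\alpha_j\in H_2(X)$, represented in $U$, with
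\[ (p_{j+1})_*\alpha_j=[S_j]\neq0\qquad\text{and}\qquad(p_j)_*\alpha_j=0. \]
If $j$ is the smallest index occurring in a non-trivial sum of these classes, then $(p_{j+1})_*$ maps the sum to $[S_j]$. So the $\alpha_j$ are linearly independent, which proves (3).

Finally, every non-empty manifold, with or without boundary, contains a contractible open set. By (3), $X$ contains none.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:dim}]
Apply Theorem \ref{T:main} to a flat $4$-torus of diameter $1/4$, with $\min(\varepsilon,\frac1{16})$ in place of $\varepsilon$. Let $T^{k-4}$ be a flat torus of diameter at most $1/4$, and let $T_i^{n-k-2}$ be flat tori whose diameters tend to $0$. For large $i$ the $n$-manifolds $M_i\times T^{k-4}\times T_i^{n-k-2}$ have $|\Ric|\leq\varepsilon$ and diameter at most $1$. They converge to $X\times T^{k-4}$, which has rectifiable dimension $k$. Every non-empty open subset of this space contains a set $U\times\{t\}$ with $U\subseteq X$ open and non-empty. By Theorem \ref{T:main} (3) it has non-trivial second homology, so it is not contractible. Hence no non-empty open subset is a manifold.
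\end{proof}

\end{document}
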